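# Hausdorff Dimension of the Attracting Tori of Kaplan, Mallet-Paret and Yorke

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the graph of a Weierstrass-type function, built from an ergodic endomorphism of a torus of any dimension and any smooth generator, has equal Hausdorff and box dimensions, and we compute their value. This determines the Hausdorff dimension of the nowhere differentiable attracting tori of Kaplan, Mallet-Paret and Yorke; for expanding endomorphisms we also treat vector-valued Lipschitz generators. The tools are Fourier analysis on solenoids, mutual information and differentiation of measures.

## 1. Introduction

Throughout, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $e(x)=\exp(2\pi ix)$, and $\mathbb B(y,r)$ is a closed ball. The letters $C,c$ stand for positive constants. For a finite measure $\mu$ we write $\dim\mu\ge s$ if $\liminf_{r\to0}\log\mu(\mathbb B(y,r))/\log r\ge s$ almost everywhere. We call $\mu$ *exact dimensional of dimension* $s$ if the limit exists and equals $s$ almost everywhere.

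Let $A$ be a nonsingular integer $d\times d$ matrix, $B$ its transpose, and $a_1,\dots,a_d$ the logarithms of the moduli of its eigenvalues. We always assume that $A$ is *ergodic*, that is, no eigenvalue is a root of unity. It is *expanding* if every $a_i>0$. Fix a real $\lambda$ with $0<|\lambda|<1$ and put $b=\log(1/|\lambda|)$. For a Lipschitz map $\phi:\mathbb T^d\to\mathbb R^m$ define
$$W(x)=\sum_{n\ge0}\lambda^n\phi(A^nx).$$
We denote the graph of $W$ by $\Gamma$, and the lift of Lebesgue measure to $\Gamma$ by $\sigma$.

In [9] Kaplan, Mallet-Paret and Yorke studied the maps
$$f(x,y)=(Ax,\lambda y+\psi(x)),\qquad (x,y)\in\mathbb T^d\times\mathbb R,\quad A\in GL_d(\mathbb Z).\tag{1.1}$$
The attractor of $f$ is the torus $\Gamma$ attached to the pair $(A^{-1},\psi\circ A^{-1})$, and $\sigma$ is the physical measure. They showed that the box dimension of this torus almost always equals the Lyapunov dimension. The Kaplan–Yorke conjecture [6] concerns the dimension of the physical measure, however, and box dimension does not bound that from below. This leaves the following:

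*Problem:* Find the Hausdorff dimension of $\Gamma$ and the dimension of $\sigma$ when $d\ge2$. Do they agree with the box dimension?

**Remark 1.1.** For $d=1$ the answer is known. Shen [18], following Barański, Bárány and Romanowska [1], settled the case of the cosine. Ren and Shen treated all real analytic $\phi$, both scalar [16] and vector-valued [17]. Li, Pan, Tong and Xu [12] treated scalar $\phi\in C^r$, $r>1$. Iuzhakov [8] for the cosine, and Liu [13] for analytic $\phi$, allow non-integer bases, which we do not consider. For $d=2$, Díaz, Gelfert, Gröger and Jäger [3] extended the box dimension formula to nonlinear skew products. We know of no earlier result that gives the Hausdorff dimension for general $\phi$ when $d\ge2$.

Extend the Fourier coefficients $\hat\phi$ by zero from $\mathbb Z^d$ to $\mathbb Q^d$. For nonzero $k\in\mathbb Q^d$, let $\rho(k)$ be the largest modulus of an eigenvalue of $A$ whose generalized eigenspace is not orthogonal to $k$. Then $|B^nk|\ge c\rho(k)^n$ for $n\ge0$. Since $|\hat\phi(j)|\le C/|j|$, the series
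$$\kappa(k)=\sum_{n\in\mathbb Z}\lambda^n\hat\phi(B^{-n}k)$$
converges absolutely whenever $|\lambda|\rho(k)>1$, and $\kappa(Bk)=\lambda\kappa(k)$. We call $k$ *rough* if $|\lambda|\rho(k)>1$ and $\kappa(k)\ne0$. Let $\rho_\phi$ be the maximum of $\rho(k)$ over rough $k$, with $\rho_\phi=1/|\lambda|$ if there is none, and put
$$\alpha=b/\log\rho_\phi\in(0,1].$$
Our main result solves the problem for every smooth $\phi$.

**Theorem 1.1.** *Let $m=1$. Assume that $\phi\in C^\infty$, or that $\phi$ is Lipschitz and no eigenvalue of $A$ is an algebraic unit (as happens when $A$ is expanding). Then*
$$\dim_H\Gamma=\dim_B\Gamma=d+1-\alpha,$$
*and $\sigma$ is exact dimensional of this dimension. Moreover $\alpha$ is the supremum of the Hölder exponents $\le1$ of $W$.*

For example, if $\phi(x)=\cos(2\pi k\cdot x)$ with $k\in\mathbb Z^d\setminus\{0\}$ and $|\lambda|\rho(k)>1$, then $\kappa(k)=1/2$ and the dimension is $d+1+\log|\lambda|/\log\rho(k)$.

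For vector-valued $\phi$ several directions of the base can lose dimension at once. Let $E_*\subseteq\mathbb R^d$ be the sum of the generalized eigenspaces of $A$ for the eigenvalues of modulus $>1/|\lambda|$. For $a\ge b$ put
$$D(a)=\frac1a\Big(\sum_{i=1}^d\max(a_i,a)+m(a-b)\Big).$$

**Theorem 1.2.** *Let $A$ be expanding and let $\phi:\mathbb T^d\to\mathbb R^m$ be Lipschitz. Assume that, for every nonzero $\tau\in E_*$, the vectors $\kappa(k)$ with $k\cdot\tau\neq0$ span $\mathbb C^m$. Then*
$$\dim_H\Gamma=\dim_B\Gamma=\min_{a\ge b}D(a),$$
*and $\sigma$ is exact dimensional of this dimension.*

If $A=qI$ and $|\lambda|q>1$, the minimum is $\min\{d/\alpha,\ d+m(1-\alpha)\}$.

**Corollary 1.1.** *For every $\psi\in C^\infty$, the Hausdorff and box dimensions of the attracting torus of (1.1) coincide with the dimension of its physical measure. If $A$ is hyperbolic with irreducible characteristic polynomial, then either the torus is $C^\infty$ or this common value is the Lyapunov dimension of $f$.*

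*Proof.* Apply Theorem 1.1 to $(A^{-1},\psi\circ A^{-1})$, and let $B,\phi,\kappa$ refer to this pair. If $\rho_0$ is the spectral radius of $A^{-1}$, the Lyapunov dimension is $d+\max\{0,1-b/\log\rho_0\}$. Irreducibility gives $\rho(k)=\rho_0$ for all $k\neq0$. So the two values agree unless $|\lambda|\rho_0>1$ and every $\kappa(k)$ vanishes. In that case, for $k\ne0$,
$$\hat W(k)=\sum_{n\ge0}\lambda^n\hat\phi(B^{-n}k)=-\sum_{n\ge1}\lambda^{-n}\hat\phi(B^nk).$$
By hyperbolicity there are $c>0$ and $\theta>1$ such that each $k$ satisfies $|B^nk|\ge c\theta^n|k|$ for all $n\ge0$, or $|B^{-n}k|\ge c\theta^n|k|$ for all $n\ge0$. Hence $\hat W$ decays faster than every power. ∎

The upper bounds in the theorems are elementary.

**Lemma 1.1.** *For every $a\ge b$, $\overline{\dim}_B\Gamma\le D(a)$.*

*Proof.* Fix $\varepsilon>0$ and put $\bar a_i=\max(a_i,a)$. Choose a basis $v_1,\dots,v_d$ of $\mathbb R^d$ with $|A^lv_i|\le Ce^{(a_i+\varepsilon)l}$ for $l\ge0$. Cover $\mathbb T^d$ by $O(e^{n\sum\bar a_i})$ parallelepipeds with edges $e^{-\bar a_in}v_i$. On each of them the $l$-th term of $W$, for $l<n$, oscillates by at most
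$$Ce^{\varepsilon n}\sum_ie^{-bl+\bar a_i(l-n)}\le Ce^{(\varepsilon-b)n}.$$
The remaining terms contribute $O(e^{-bn})$. So the graph over each parallelepiped is covered by $O((ne^{(a-b+\varepsilon)n})^m)$ balls of radius $e^{-an}$. ∎

If $\overline{\dim}_B\Gamma\le s$ and $\dim\sigma\ge s$, then $\dim_H\Gamma=\dim_B\Gamma=s$ and $\sigma$ is exact dimensional of dimension $s$ [4, Chapter 10]. Our task is therefore to bound $\dim\sigma$ from below.

Section 2 replaces $W$ by a self-affine process $F$ on a solenoid. Section 3 bounds $\dim\sigma$ in terms of the dimension $\beta$ of the occupation measures of $F$. Section 4 shows that small translations of the solenoid make these measures nearly invariant under translation, which forces $\beta$ to be large. Section 5 constructs the translations and completes the proofs. Two appendices contain the covering lemmas and a lacunary estimate.

**Remark 1.2.** The two-sided series and the sums $\kappa(k)$ go back to [9], and the reduction to projected measures to Ledrappier [10]. Section 3 adapts arguments of Ledrappier and Young [11] and of Feng and Hu [5] to Gaussian digits. The idea of comparing two nearby projections is Wu's [19]; there and in [12] it is combined with sumset estimates. We extract translation invariance instead, in the spirit of Hochman [7] and Benoist and Quint [2]. The translations in Proposition 5.2 appear for $d=1$ in Liu's paper [13]: changing the remote past, or moving along a contracting Galois conjugate, with three regimes and a passage to the derivative in one of them.

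## 2. Increments on the Solenoid

Let
$$\Omega=\{\omega\in(\mathbb T^d)^{\mathbb Z}:\omega_{n+1}=A\omega_n\text{ for all }n\},$$
with Haar probability measure $P$. The matrix $A$ acts on $\Omega$ as an automorphism. A vector $u\in\mathbb R^d$ acts by translation by $(A^nu \bmod\mathbb Z^d)_n$.

The characters $\chi_k$ of $\Omega$ are indexed by $\Lambda=\bigcup_nB^n\mathbb Z^d$, where $\chi_{B^nj}(\omega)=e(j\cdot\omega_n)$ for $j\in\mathbb Z^d$. We have $\chi_k(A\omega)=\chi_{Bk}(\omega)$ and $\chi_k(u)=e(k\cdot u)$. The annihilator of $\{\omega_n=0\}$ is $B^n\mathbb Z^d$. Every nonzero $k$ has an infinite $B$-orbit, so $A$ is ergodic on $\Omega$. Rough frequencies lie in $\Lambda$.

For use in an induction, from now on we also allow $\lambda$ to be complex when $\phi$ takes values in $\mathbb C=\mathbb R^2$.

We call an $A$-invariant subspace $E\subseteq E_*$ *fast*, and put $h(E)=\log|\det A|_E|$. For $t\in E$ define
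$$F(\omega,t)=\sum_{n\in\mathbb Z}\lambda^n\big(\phi(\omega_n+A^nt)-\phi(\omega_n)\big).$$
The terms with $n\ge0$ are $O(|\lambda|^n)$, and those with $n<0$ have summable Lipschitz constants in $t$. Hence $F$ is continuous and $|F(\omega,t)|\le C(1+|t|)$. Also $t\mapsto F(\omega,t)-W(\omega_0+t)$ is Lipschitz, uniformly in $\omega$. Directly from the definition,
$$F(\omega,t+t')=F(\omega,t)+F(\omega+t,t'),\qquad F(\omega,t)=\lambda F(A\omega,At),\tag{2.1}$$
$$\int F(\omega,t)\overline{\chi_k(\omega)}\,dP(\omega)=\kappa(k)\big(e(k\cdot t)-1\big).\tag{2.2}$$
The right side of (2.2) is read as $0$ when $k\perp E$.

**Lemma 2.1.** *$W$ is Hölder continuous with every exponent $\alpha'<\alpha$.*

*Proof.* Write $\mathbb R^d=V^+\oplus V^-$, where $V^+$ corresponds to the eigenvalues of modulus $>\rho_\phi$ and $V^-$ to the others. The space $V^+$ is fast. If $k\not\perp V^+$, then $\rho(k)>\rho_\phi$, so $\kappa(k)=0$. By (2.2), $F$ vanishes on $\Omega\times V^+$, and thus $W$ is Lipschitz along $V^+$. For $v\in V^-$,
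$$|W(x+v)-W(x)|\le C\sum_{n\ge0}|\lambda|^n\big((\rho_\phi+\varepsilon)^n|v|\big)^{\alpha'},$$
and the series converges if $\varepsilon$ is small. ∎

**Lemma 2.2.** *To prove Theorem 1.1, it suffices to show that $\dim\sigma\ge d+1-\alpha$ when the rough frequencies span $\mathbb Q^d$.*

*Proof.* The graph of an $\alpha'$-Hölder function has upper box dimension at most $d+1-\alpha'$. By Lemma 2.1, all assertions of the theorem therefore follow from $\dim\sigma\ge d+1-\alpha$. This inequality is trivial if there is no rough frequency.

Otherwise the rough frequencies span a $B$-invariant space, which we may take to be $\mathbb Q^{d'}\times\{0\}$ after an integral change of basis. The projection $\pi:\mathbb T^d\to\mathbb T^{d'}$ satisfies $\pi A=A'\pi$, where the eigenvalues of $A'$ are among those of $A$. Let $\phi'\circ\pi$ be the average of $\phi$ over the fibres of $\pi$, and let $W'$ be the function attached to $(A',\phi')$. Then $\phi'$ is as regular as $\phi$ and has the same rough frequencies, while $\phi-\phi'\circ\pi$ has none.

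By Lemma 2.1, $W-W'\circ\pi$ is Hölder with every exponent $<1$. The vertical shear by this function and its inverse are then Hölder with every exponent $<1$, so they preserve inequalities $\dim\geq s$. Finally, the graph measure of $W'\circ\pi$ is the product of the graph measure of $W'$ and Lebesgue measure on $\mathbb T^{d-d'}$. Lemma A.3 completes the reduction. ∎

## 3. Dimension Properties of Occupation Measures

Fix a nonzero fast subspace $E$ with a Euclidean norm. If $A|_E$ is a similarity for some such norm, we use that norm. Let $\omega$ have law $P$, and let $s_0,s_1,\dots$ be independent standard Gaussian vectors in $E$, independent of $\omega$. Put
$$t=\sum_{j\ge0}A^{-j}s_j,\qquad Y=F(\omega,t).$$
The law $\gamma$ of $t$ is a nondegenerate Gaussian. The *occupation measure* $\mu_\omega$ is the image of $\gamma$ under $F(\omega,\cdot)$.

The map
$$T(\omega,s_0,s_1,\dots)=(A(\omega+s_0),s_1,s_2,\dots)$$
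preserves the joint law, and its value is independent of $s_0$. It is mixing, as one sees by testing on products of a character of $\Omega$ and a function of finitely many $s_j$. By (2.1),
$$t=s_0+A^{-1}(t\circ T),\qquad Y=F(\omega,s_0)+\lambda\,(Y\circ T).\tag{3.1}$$

Let $H$ be a function of $(\omega,t)$. We write $R_H$ for the density of the conditional law of $s_0$ given $H$ relative to the law of $s_0$, evaluated at $s_0$. Given $s_0$, the vector $t$ is Gaussian with covariance strictly smaller than that of $\gamma$, so its density relative to $\gamma$ is at most $Ce^{C|s_0|^2}$. Hence $R_H\le Ce^{C|s_0|^2}$. Also $\Pr(R_H<\varepsilon)\le\varepsilon$, so $\log R_H$ is integrable.

The mean $I(H)=\mathbb E\log R_H$ is the mutual information of $s_0$ and $H$. It does not increase when $H$ is replaced by a function of $H$. We have $I(\omega)=0$, and the formula for Gaussian entropy gives $I(\omega,t)=h(E)$. Define
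$$\iota=I(\omega,Y),\qquad\beta=\iota/b.$$

**Proposition 3.1.** *The following assertions hold:*

1. *For almost every $\omega$, $\mu_\omega$ is exact dimensional of dimension $\beta$.*
2. *Let $E'\subsetneq E$ be invariant, and let $A$ act on $E/E'$ as a similarity of ratio $e^a$ for some norm. Then the conditional law of $t\bmod E'$ given $(\omega,Y)$ is almost surely exact dimensional of dimension $(I(\omega,Y,t\bmod E')-\iota)/a$.*

*Proof.* In case (1) put $Z=Y$, $G=\omega$ and $a=b$. In case (2) put $Z=t\bmod E'$ and $G=(\omega,Y)$. Let $\mu$ be the law of $Z$ given $G$, and $\mu^1$ its law given $(G,s_0)$.

By (3.1), the pairs $(G,s_0)$ and $(G\circ T,s_0)$ determine each other. Moreover $Z$ is the image of $Z\circ T$ under a similarity of ratio $e^{-a}$ determined by $(G,s_0)$. So $\mu^1$ is the image of $\mu\circ T$ under the same similarity. Put
$$M_n=-\log\mu(\mathbb B(Z,e^{-an})),\qquad R_n=\frac{\mu^1(\mathbb B(Z,e^{-an}))}{\mu(\mathbb B(Z,e^{-an}))}.$$
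Then
$$M_n=\log R_n+M_{n-1}\circ T.\tag{3.2}$$
The variable $M_0$ is integrable. Indeed, its mean is at most the entropy of the cell containing $Z$ in a grid of small mesh, and this is finite because $\mathbb E|Z|<\infty$.

By Bayes' formula, $\mu^1$ has a density relative to $\mu$ that is bounded by $Ce^{C|s_0|^2}/R_G$ and has the value $R=R_{(G,Z)}/R_G$ at $Z$. By Lemma A.1, $R_n\to R$ almost surely and $\Pr(\inf_nR_n<\varepsilon)\le C\varepsilon$. Hence $\sup_n|\log R_n|$ is integrable.

Maker's theorem [14] states that if $T$ is ergodic, $f_n\to f$ almost surely and $\sup|f_n|$ is integrable, then $n^{-1}\sum_{j<n}f_{n-j}\circ T^j\to\mathbb Ef$ almost surely. Iterating (3.2), we obtain
$$M_n/n\to\mathbb E\log R=I(G,Z)-I(G)\quad\text{almost surely}.$$
This proves both assertions. ∎

**Corollary 3.1.** *Let $\lambda$ be real. Then $\dim\sigma\ge d-\dim E+\beta$. If $E'$ and $a$ are as in Proposition 3.1(2), and $t$ is almost surely a function of $(\omega,Y,t\bmod E')$, then*
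$$\dim\sigma\ge d-\dim E+\beta+\frac{h(E)-\beta b}{a}.\tag{3.3}$$

*Proof.* Given $\omega$, the laws of $Y$ and of $(Y,t\bmod E')$ are Lipschitz images of the graph measure of $F(\omega,\cdot)$. By Proposition 3.1 and Lemma A.3, this graph measure has dimension at least $\beta$, and at least $\beta+(h(E)-\iota)/a$ under the extra hypothesis.

A bi-Lipschitz shear carries it to the graph measure of $t\mapsto W(\omega_0+t)$, and $\gamma$ is equivalent to Lebesgue measure on $E$. Since $\omega_0$ is uniformly distributed, the same bounds hold over almost every coset $x+E$. Apply Lemma A.3 to the projection along $E$. ∎

We next show that the exponent $\beta$ is visible at each individual small scale.

**Lemma 3.1.** *For every $\beta'>\beta$,*
$$\lim_{L\to\infty}\ \limsup_{r\to0}\ \Pr\big(\mu_\omega(\mathbb B(Y,Lr))>L^{\beta'}\mu_\omega(\mathbb B(Y,r))\big)=0.$$

*Proof.* We use the notation of case (1) above. Put $D_{n,j}=(M_{n+j}-M_n)/j\ge0$. By (3.2), $\mathbb E(M_n-M_{n-1})=\mathbb E\log R_n\to\iota$. So $\mathbb ED_{n,j}\to\iota$ as $n\to\infty$, for each $j$.

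The law $\mu'$ of $Y$ given $(\omega,s_0,\dots,s_{n-1})$ is the image of $\mu_{\omega\circ T^n}$ under a similarity of ratio $|\lambda|^n$. For large $j$, apply Lemma A.2 to $\mu_\omega$ and $\mu'$, with radii $|\lambda|^n$ and $|\lambda|^{n+j}$ and with $K=j$. Outside an event of probability $C/j$ it gives
$$jD_{n,j}\ge(M_j-M_0)\circ T^n-\log j.$$
Since $M_j/j\to\iota$, it follows that $\mathbb E(\iota-D_{n,j})^+\to0$ as $j\to\infty$, uniformly in $n$. Together with the convergence of the means, this yields
$$\lim_{j\to\infty}\limsup_{n\to\infty}\mathbb E|D_{n,j}-\iota|=0.$$

Now choose $n$ with $|\lambda|^{n+1}<Lr\le|\lambda|^n$, and let $j=\lceil(\log L)/b\rceil+1$. The ratio of the two masses in the statement is at most $\exp(jD_{n,j})$, and the lemma follows. ∎

## 4. Invariance Properties under Small Translations

Enlarge the probability space by a vector $\tilde t$ such that, given $(\omega,Y)$, the vectors $t$ and $\tilde t$ are independent and have the same law. Thus $(\omega,\tilde t)$ has law $P\times\gamma$ and $F(\omega,\tilde t)=Y$.

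A function $H(\omega,t)$ is almost surely a function of $(\omega,Y)$ if and only if $H(\omega,t)=H(\omega,\tilde t)$ almost surely. We say that $F$ is *injective on* $E$ if $t=\tilde t$ almost surely. By convention it is injective on $\{0\}$.

**Lemma 4.1.** *Let $E'\subset E$ be invariant and let $F$ be injective on $E'$. Then $t$ is almost surely a function of $(\omega,Y,t\bmod E')$. Hence either $F$ is injective on $E$, or $\Pr(t-\tilde t\notin E')>0$.*

*Proof.* There is a Borel map $\Phi$ with $t'=\Phi(\omega,F(\omega,t'))$ for almost all $(\omega,t')\in\Omega\times E'$. Write $t=t'+t''$, with $t'\in E'$ and $t''$ in a fixed complement. By (2.1) and the translation invariance of $P$, we have $t'=\Phi(\omega+t'',Y-F(\omega,t''))$ almost surely. ∎

Given $w_N\in\Omega$ and positive numbers $\delta_N\to0$, we call
$$X_N(\omega,\cdot)=\delta_N^{-1}\big(F(\omega+w_N,\cdot)-F(\omega,\cdot)\big)$$
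a *drift at scale* $\delta_N$ if the laws of these random functions on $E$ are tight for the topology of locally uniform convergence.

**Proposition 4.1.** *Let $X_N^1,\dots,X_N^p$ be drifts at a common scale $\delta_N$. Suppose there is $\varepsilon>0$ such that, for infinitely many $N$, with probability greater than $4\varepsilon$ the vectors*
$$X_N^i(\omega,t)-X_N^i(\omega,\tilde t),\qquad i=1,\dots,p,$$
*span a parallelepiped of $p$-dimensional volume greater than $\varepsilon$. Then $\beta\ge p$.*

*Proof.* Suppose that $\beta<\beta'<p$. We first fix the constants.

By tightness, there are a cube $\Delta\subset E$, a number $K\ge1$ and an equicontinuous family $\mathcal F$ of functions on $\Delta$, bounded by $K$, with the following property. For each $N$, outside an event of probability $\varepsilon$, we have $t,\tilde t\in\Delta$ and $X_N^i(\omega,\cdot)|_\Delta\in\mathcal F$ for all $i$.

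Put $\varepsilon_0=\varepsilon/(2K)^{p-1}<1$. Choose an integer $J$ so large that $L=32KpJ/\varepsilon_0$ satisfies $J^p/4>L^{\beta'}$ and the upper limit in Lemma 3.1 is less than $\varepsilon$. Put $\eta=\varepsilon_0/(16pJ)$. Partition $\Delta$ into finitely many cubes on which all members of $\mathcal F$ oscillate by at most $\eta$.

For a cube $S$ of the partition, let $\mu^S_\omega$ be the image of $\gamma|_S$ under $F(\omega,\cdot)$. Its density $f_S(\omega,y)$ relative to $\mu_\omega$ is the conditional probability that $t\in S$ given $\omega$ and $Y=y$. If $t\in S$ and $S'$ is any cube, put
$$q_{S'}(\omega,t)=f_{S'}(\omega,Y)/f_S(\omega,Y).$$
If $\tilde t\in\tilde S$, then $q_{\tilde S}(\omega,t)>0$ almost surely. Choose $q_0>0$ such that the event $t,\tilde t\in\Delta$, $q_{\tilde S}(\omega,t)<q_0$ has probability less than $\varepsilon$. Put $\theta=q_0/(2pJ^{p+1})$.

Call $(\omega,t)$, with $t\in S$, *good* if for all cubes $S'$ and all balls $\mathbb B$ of radius at most $r_0$ centred at $F(\omega,t)$,
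$$\big|\mu_\omega^{S'}-q_{S'}\mu_\omega^S\big|(\mathbb B)\le\theta\,\mu^S_\omega(\mathbb B),\qquad\frac1{\sqrt2}\le\frac{\mu_\omega^S(\mathbb B)}{f_S(\omega,Y)\,\mu_\omega(\mathbb B)}\le\sqrt2.\tag{4.1}$$
By Lemma A.1 we can choose $r_0>0$ such that, with probability greater than $1-\varepsilon/(p+1)$, either $t\notin\Delta$ or $(\omega,t)$ is good. The same then holds for each $(\omega+w_N^i,t)$, because it has the same law as $(\omega,t)$.

Now take a large $N$ as in the hypothesis. Write
$$\delta=\delta_N,\qquad r=\varepsilon_0\delta/8,\qquad H=KpJ\delta,$$
so that $Lr=4H\le r_0$. The exceptional events have total probability less than $4\varepsilon$. So there is a triple $(\omega,t,\tilde t)$ such that:

- $t\in S$, $\tilde t\in\tilde S$, all the drifts lie in $\mathcal F$, and the volume exceeds $\varepsilon$;
- $q=q_{\tilde S}(\omega,t)\ge q_0$;
- $(\omega,t)$ and all the pairs $(\omega+w_N^i,t)$ are good;
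- the point $y=F(\omega,t)$ satisfies $0<\mu_\omega(\mathbb B(y,Lr))\le L^{\beta'}\mu_\omega(\mathbb B(y,r))$.

Put $\mu_1=\mu_\omega^S$, $\mu_2=\mu_\omega^{\tilde S}$ and $\mathfrak m=\mu_1(\mathbb B(y,4H))$.

Fix $i$. Let $\mu_1',\mu_2',q'$ be the corresponding objects for $\omega+w_N^i$. Put $u_1=\delta X_N^i(\omega,t)$, $u_2=\delta X_N^i(\omega,\tilde t)$ and $u^i=u_1-u_2$. Passing from $\mu_j$ to $\mu_j'$ moves each point by $u_j$, with an error of at most $\eta\delta$. Hence, for $j=1,2$,
$$\mu_j(\mathbb B(z,\varrho))\le\mu_j'(\mathbb B(z+u_j,\varrho+\eta\delta)),\qquad\mu_j'(\mathbb B(z,\varrho))\le\mu_j(\mathbb B(z-u_j,\varrho+\eta\delta)).$$
In particular $\mu_1'(\mathbb B(y+u_1,3H))\le\mathfrak m$. Since $y+u_1=F(\omega+w^i_N,t)$, (4.1) gives
$$|\mu_2-q\mu_1|(\mathbb B(y,4H))\le\theta\mathfrak m,\qquad|\mu_2'-q'\mu_1'|(\mathbb B(y+u_1,3H))\le\theta\mathfrak m.$$

Let $|z-y|\le2H-2K\delta$ and $\varrho+2\eta\delta\le\delta$. Then every ball below lies in the region where the relevant estimate applies. If $q'\ge q$, then
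$$\begin{aligned}q\,\mu_1(\mathbb B(z,\varrho))&\le q'\mu_1'(\mathbb B(z+u_1,\varrho+\eta\delta))\le\mu_2'(\mathbb B(z+u_1,\varrho+\eta\delta))+\theta\mathfrak m\\&\le\mu_2(\mathbb B(z+u^i,\varrho+2\eta\delta))+\theta\mathfrak m\le q\,\mu_1(\mathbb B(z+u^i,\varrho+2\eta\delta))+2\theta\mathfrak m.\end{aligned}$$
If $q'<q$, then
$$\begin{aligned}q\,\mu_1(\mathbb B(z,\varrho))&\le\mu_2(\mathbb B(z,\varrho))+\theta\mathfrak m\le\mu_2'(\mathbb B(z+u_2,\varrho+\eta\delta))+\theta\mathfrak m\\&\le q'\mu_1'(\mathbb B(z+u_2,\varrho+\eta\delta))+2\theta\mathfrak m\le q\,\mu_1(\mathbb B(z-u^i,\varrho+2\eta\delta))+2\theta\mathfrak m.\end{aligned}$$
After changing the sign of $u^i$ in the second case, we have for every $i$
$$\mu_1(\mathbb B(z+u^i,\varrho+2\eta\delta))\ge\mu_1(\mathbb B(z,\varrho))-2\theta\mathfrak m/q_0.\tag{4.2}$$

We have $|u^i|\le2K\delta$. By the volume bound, each $u^i$ is at distance at least $\varepsilon_0\delta$ from the span of the others. Therefore the $J^p$ balls
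$$\mathbb B\Big(y+\sum_in_iu^i,\ r+2\eta\delta\sum_in_i\Big),\qquad(n_i)\in\{1,\dots,J\}^p,$$
whose radii are at most $\varepsilon_0\delta/4$, are disjoint. They lie in $\mathbb B(y,4H)$.

Each of them is reached from $\mathbb B(y,r)$ by at most $pJ$ applications of (4.2), so its $\mu_1$-mass is at least $\mu_1(\mathbb B(y,r))-\mathfrak m/J^p$. Summing gives $2\mathfrak m\ge J^p\mu_1(\mathbb B(y,r))$. By the second part of (4.1),
$$\mu_\omega(\mathbb B(y,Lr))\ge\tfrac14J^p\mu_\omega(\mathbb B(y,r))>L^{\beta'}\mu_\omega(\mathbb B(y,r)).$$
This contradicts the choice of the triple. ∎

Taking $p=1$, we see that if $\beta<1$, then every drift satisfies
$$X_N(\omega,t)-X_N(\omega,\tilde t)\to0\quad\text{in probability}.\tag{4.3}$$

**Corollary 4.1.** *Let $\phi$ be complex-valued, and let $A|_E$ be a similarity of ratio $\rho$. Suppose there are a drift $X_N$ and real-linear maps $\Theta_N(\omega):E\to\mathbb C$ such that $X_N-\Theta_N\to0$ locally uniformly in probability, and $P(\|\Theta_N\|>c)\ge c$ for all large $N$. Then $\beta\ge1$.*

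*Proof.* Suppose that $\beta<1$. By (4.3), $\Theta_N(\omega)(t-\tilde t)\to0$ in probability. Put
$$f(\omega)=\min_{\|\Theta\|=1}\mathbb E\big(\min\{1,|\Theta(t-\tilde t)|\}\,\big|\,\omega\big).$$
The integral of $f$ over $\{\|\Theta_N\|>c\}$ tends to zero. These sets have measure at least $c$, so $P(f=0)>0$.

Now $f(\omega)=0$ exactly when some nonzero real linear functional $\ell$ on $E$ agrees, Lebesgue almost everywhere, with a Borel function of $F(\omega,\cdot)$. By (2.1) this condition is invariant under $\omega\mapsto A\omega$. By ergodicity it holds for almost every $\omega$.

For such an $\omega$, the mutual information of $s_0$ and $F(\omega,t)$ is at least that of $s_0$ and $\ell(t)$. The latter equals $\log\rho$, because conditioning on $s_0$ divides the variance of the Gaussian variable $\ell(t)$ by $\rho^2$. Hence $\iota\ge\log\rho>b$, a contradiction. ∎

## 5. Construction of Drifts

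For $w\in\Omega$ put $g_w(\omega,t)=F(\omega+w,t)-F(\omega,t)$. We call $w$ *tame* if $|g_w(\omega,t)|\le C|t|$ and $g_w(\omega,\cdot)$ has a derivative $\Theta_w(\omega)$ at $t=0$ for almost every $\omega$.

If $w_n=0$ for some $n$, then $w$ is tame. Indeed, the terms of $g_w$ with index $\ge n$ vanish. The others have summable Lipschitz constants, and each is almost surely differentiable at $0$ by Rademacher's theorem.

**Lemma 5.1.** *Let $w$ be tame.*

1. *For $\tau\in E$, the $k$-th Fourier coefficient of $\Theta_w(\cdot)\tau$ is $2\pi i(k\cdot\tau)(\chi_k(w)-1)\kappa(k)$.*
2. *The choices $w_N=A^Nw$ and $\delta_N=|\lambda|^{-N}\|A^{-N}|_E\|$ define a drift, and*
$$X_N(\omega,t)-\delta_N^{-1}\lambda^{-N}\Theta_w(A^{-N}\omega)A^{-N}t\to0$$
*locally uniformly in $t$, in probability.*

*Proof.* The first assertion follows from (2.2) by dominated convergence.

For the second, $\delta_N\to0$ because $E$ is fast. By (2.1),
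$$X_N(\omega,t)=\delta_N^{-1}\lambda^{-N}g_w(A^{-N}\omega,A^{-N}t).$$
Put $\varepsilon_N=\|A^{-N}|_E\|$ and $\omega'=A^{-N}\omega$. For $|t|\le R$ the error is at most
$$\varepsilon_N^{-1}\sup_{|t'|\le R\varepsilon_N}|g_w(\omega',t')-\Theta_w(\omega')t'|.$$
This tends to zero in probability, since $\omega'$ has law $P$. The linear terms are uniformly bounded, which gives tightness. ∎

Write $A$ as a commuting product of a semisimple and a unipotent matrix. Filter $E_*$ first by decreasing modulus of the eigenvalues and then, within each modulus, by the kernels of the powers of the unipotent part minus the identity. This gives invariant subspaces
$$\{0\}=E_0\subsetneq E_1\subsetneq\dots\subsetneq E_n=E_*$$
with two properties:

- $A$ acts on each $E_i/E_{i-1}$ as a similarity for a suitable norm, and the ratios do not increase with $i$.
- If $\tau\in E_i\setminus E_{i-1}$, then $\inf_{N\ge0}|A^{-N}\tau|/\|A^{-N}|_{E_i}\|>0$.

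**Proposition 5.1.** *Under the hypotheses of Theorem 1.2, let $E=E_i$. If $\Pr(t-\tilde t\notin E_{i-1})>0$, then $\beta\ge m$.*

*Proof.* The subgroup of those $w$ with $w_n=0$ for some $n$ has annihilator $\bigcap_nB^n\mathbb Z^d$. This is $\{0\}$ because $A$ is expanding. So the subgroup is dense, and it contains a countable dense subgroup $\Xi$.

Let $\mathcal V(\omega)\subseteq\operatorname{Hom}(E,\mathbb R^m)$ be the span of the maps $\Theta_w(\omega)$, $w\in\Xi$. The identity
$$\Theta_{w+w'}(\omega)=\Theta_w(\omega)+\Theta_{w'}(\omega+w)$$
shows that $\mathcal V$ is invariant under translation by $\Xi$. Hence it is almost everywhere constant.

For nonzero $\tau\in E$ we have $\mathcal V\tau=\mathbb R^m$. Otherwise some real functional $\ell\ne0$ would annihilate $\Theta_w(\omega)\tau$ for all $w\in\Xi$ and almost all $\omega$. By Lemma 5.1(1) and the density of $\Xi$, it would then annihilate every $\kappa(k)$ with $k\cdot\tau\ne0$, contrary to hypothesis.

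Choose $c,\varepsilon>0$ such that, with probability greater than $2\varepsilon$,
$$|A^{-N}(t-\tilde t)|\ge c\,\|A^{-N}|_E\|\quad\text{for all }N\ge0.$$
Choose $w^1,\dots,w^l\in\Xi$ such that the maps $\Theta_{w^j}(\omega)$ span $\mathcal V$ with probability greater than $1-\varepsilon$. By compactness of the unit sphere of $E$, there are $c'>0$ and a set $\Omega'$ with $P(\Omega')>1-\varepsilon$ having the following property. For every $\omega\in\Omega'$ and every unit vector $\tau$, some $m$ of the vectors $\Theta_{w^j}(\omega)\tau$ span a volume of at least $c'$.

Let $X_N^1,\dots,X_N^l$ be the drifts given by Lemma 5.1(2). With probability greater than $\varepsilon$, the displayed inequality holds and $A^{-N}\omega\in\Omega'$. On that event, the linear terms of some $m$ of the vectors $X_N^j(\omega,t)-X_N^j(\omega,\tilde t)$ span a volume of at least $c^mc'$. One fixed choice of $m$ indices works with probability at least $\varepsilon/l^m$ for infinitely many $N$. The error terms tend to zero in probability, so Proposition 4.1 applies with $p=m$. ∎

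For automorphisms the past cannot be changed independently of the present, and a different source of drift is needed.

**Proposition 5.2.** *Let $\lambda\in\mathbb C$ and $\phi:\mathbb T^d\to\mathbb C$. Let $\xi$ be an eigenvalue of $A$ with $\rho=|\xi|>1/|\lambda|>1$, let $v\in\mathbb Q(\xi)^d$ be an eigenvector for $\xi$, and let $E$ be the real span of $\operatorname{Re}v$ and $\operatorname{Im}v$. Assume that some $k\in\Lambda$ satisfies $k\cdot v\ne0$ and $\kappa(k)\ne0$. Assume also that $\phi\in C^\infty$, or that $\phi$ is Lipschitz and $\xi$ is not a unit. Then $\beta\ge1$.*

*Proof.* Here $A|_E$ is a similarity of ratio $\rho$. Suppose that some tame $w$ satisfies $\chi_k(w)\ne1$. By Lemma 5.1(1), $\Theta_w$ is nonzero on a set of positive measure. The linear term in Lemma 5.1(2) has norm $\|\Theta_w(A^{-N}\omega)\|$, so Corollary 4.1 gives $\beta\ge1$. We use this observation in the first two of four cases.

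*Case 1: $\xi$ is not a unit.* Suppose that $B^{-n}k\in\mathbb Z^d$ for all $n\ge0$. Then all the numbers $\xi^{-n}(k\cdot v)=B^{-n}k\cdot v$ lie in the finitely generated group $\mathbb Z^d\cdot v$, so $\xi^{-1}$ is an algebraic integer, which is false. Replacing $k$ by some $B^{-n}k$, we may therefore assume that $k\notin\mathbb Z^d$. Then there is $w$ with $w_0=0$ and $\chi_k(w)\ne1$, and this $w$ is tame.

In the remaining cases $\xi$ is a unit and $\phi\in C^\infty$. Then $\xi$ has a Galois conjugate $\zeta$ with $|\zeta|<1$. The corresponding conjugate $z$ of $v$ satisfies $Az=\zeta z$ and $k\cdot z\ne0$. If $u$ is a real multiple of $\operatorname{Re}z$ or $\operatorname{Im}z$, then $|A^nu|\le C|\zeta|^n$ for all $n\in\mathbb Z$. We use induction on the least $j\ge0$ with $|\lambda\zeta^{j+1}|\rho\le1$. Cases 2 and 3 form the base $j=0$.

*Case 2: $|\lambda\zeta|\rho<1$.* Choose $u$ as above with $e(k\cdot u)\ne1$. The $t$-derivative of the $n$-th term of $g_u$ has norm at most $C(|\lambda|\rho)^n\min\{1,|\zeta|^n\}$. These bounds are summable over $n\in\mathbb Z$, so $u$ is tame.

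*Case 3: $|\lambda\zeta|\rho=1$.* Take $w_N=A^Nu$ and $\delta_N=\sqrt N|\zeta|^N$, where $u\in\{\operatorname{Re}z,\operatorname{Im}z\}$ will be chosen depending on $N$. The $n$-th term of $g_{w_N}(\omega,t)$ is $\lambda^n$ times the mixed second difference of $\phi$ at $\omega_n$ with steps $A^{n+N}u$ and $A^nt$.

Let $t$ be bounded. The terms with $n\ge0$ are $O(|\lambda|^n|\zeta|^{n+N})$, and those with $n<-N$ are $O((|\lambda|\rho)^n)$. Both groups sum to $O(|\zeta|^N)$. For $-N\le n<0$, replacing the second difference by the Hessian $\phi''$ causes an error $O(|\zeta|^N(|\zeta|^{n+N}+\rho^n))$. These errors also sum to $O(|\zeta|^N)$. Thus $X_N=\Theta_N+O(N^{-1/2})$ locally uniformly, where
$$\Theta_N(\omega)t=N^{-1/2}|\zeta|^{-N}\sum_{n=-N}^{-1}\lambda^n\phi''(\omega_n)(A^{n+N}u,A^nt).$$

Expanding $\phi$ in its Fourier series gives
$$\Theta_Nt=N^{-1/2}\sum_{j\in\mathbb Z^d}\hat\phi(j)\sum_{n=-N}^{-1}c_{j,n}\chi_{B^nj},\qquad c_{j,n}=-4\pi^2|\zeta|^{-N}\lambda^n(j\cdot A^{n+N}u)(j\cdot A^nt).$$
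Here $|c_{j,n}|\le C|j|^2|t|$, and $c_{j,n}=0$ if $j\cdot v=0$. By Lemma B.1,
$$\|\Theta_Nt\|_{L^4(P)}\le C|t|\sum_j|j|^2|\hat\phi(j)|\le C|t|.$$
In particular $X_N$ is a drift.

For $-2N/3\le n\le-N/3$, the coefficient of $\chi_{B^nk}$ in $\Theta_Nt$ is
$$-4\pi^2N^{-1/2}|\zeta|^{-N}\lambda^n(k\cdot A^{n+N}u)(k\cdot A^nt)\big(\kappa(k)+o(1)\big),$$
uniformly in $n$. Sum its squared modulus over the two choices of $u$ and over $t$ in an orthonormal basis of $E$. The factor $|k\cdot A^{n+N}u|^2$ sums to $|\zeta|^{2(n+N)}|k\cdot z|^2$, and the factor $|k\cdot A^nt|^2$ sums to a positive constant times $\rho^{2n}$. Since $|\lambda\zeta|\rho=1$, the total is at least $c/N$.

The frequencies $B^nk$ are distinct. By Parseval's identity, for each large $N$ one choice of $u$ gives $\int\|\Theta_N\|^2\,dP\ge c$. With the $L^4$ bound, the Paley–Zygmund inequality yields $P(\|\Theta_N\|>c')\ge c'$. Corollary 4.1 now gives $\beta\ge1$.

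*Case 4: $|\lambda\zeta|\rho>1$.* For $u\in\{\operatorname{Re}z,\operatorname{Im}z\}$ put
$$F_u(\omega,t)=\sum_{n\in\mathbb Z}\lambda^n\big(\nabla\phi(\omega_n+A^nt)-\nabla\phi(\omega_n)\big)\cdot A^nu.$$
The terms are $O(|\lambda\zeta|^n)$ for $n\ge0$ and $O((|\lambda\zeta|\rho)^n|t|)$ for $n<0$. So the series converges uniformly for bounded $t$, and $F_u$ is the continuous derivative of $F$ in the direction $u$. Therefore $w_N=u/N$ and $\delta_N=1/N$ define a drift that converges to $F_u$.

Suppose that $\beta<1$. By (4.3), $F_u(\omega,t)=F_u(\omega,\tilde t)$ almost surely. Hence
$$Y^\sharp=F_{\operatorname{Re}z}(\omega,t)+iF_{\operatorname{Im}z}(\omega,t)$$
is almost surely a function of $(\omega,Y)$.

But $Y^\sharp$ is the variable $Y$ attached to the data $\lambda^\sharp=\lambda\zeta$ and $\phi^\sharp=z\cdot\nabla\phi$. These data satisfy $|\lambda^\sharp|\rho>1$ and
$$\kappa^\sharp(k)=2\pi i(k\cdot z)\kappa(k)\ne0.$$
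The induction hypothesis applies to them and gives
$$\log(1/|\lambda\zeta|)\le I(\omega,Y^\sharp)\le I(\omega,Y)<\log(1/|\lambda|).$$
This is impossible, because $|\zeta|<1$. ∎

We now prove Theorem 1.1. By Lemma 2.2 we may assume that the rough frequencies span $\mathbb Q^d$. Let $\xi$ be an eigenvalue of maximal modulus, with eigenvector $v\in\mathbb Q(\xi)^d$. Some rough $k$ has $k\cdot v\ne0$, so $\rho_\phi=|\xi|$. Proposition 5.2 gives $\beta\ge1$ for the associated line or plane $E$. Apply (3.3) with $E'=\{0\}$ and $a=\log|\xi|$. Since $h(E)=a\dim E$, we obtain
$$\dim\sigma\ge d+\beta(1-\alpha)\ge d+1-\alpha.$$
This proves Theorem 1.1.

Finally we prove Theorem 1.2. By Lemma 1.1 it suffices to find one $a\ge b$ with $\dim\sigma\ge D(a)$. If $E_*=\{0\}$, then $\dim\sigma\ge d=D(b)$. If $F$ is injective on $E_*\neq\{0\}$, then $\iota=h(E_*)$, and Corollary 3.1 gives
$$\dim\sigma\ge d-\dim E_*+h(E_*)/b=D(b).$$

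Otherwise let $i$ be the least index such that $F$ is not injective on $E=E_i$, and let $e^a$ be the ratio of $A$ on $E_i/E_{i-1}$. By Lemma 4.1 and Proposition 5.1 we have $\beta\ge m$, and (3.3) holds with $E'=E_{i-1}$. Since $a>b$, the right side of (3.3) increases with $\beta$. The eigenvalues of $A$ on $E$ have modulus at least $e^a$, and the remaining ones have modulus at most $e^a$. Hence
$$\dim\sigma\ge d-\dim E+m+\frac{h(E)-mb}{a}=D(a).$$
This proves Theorem 1.2.

## Appendix A. Differentiation and Covering

In this appendix, measures are Borel probability measures on Euclidean spaces, and $C$ depends only on the dimension.

**Lemma A.1.** *The following assertions hold:*

1. *If $f\in L^1(\mu)$, then for $\mu$-almost every $y$, $\int_{\mathbb B(y,r)}|f-f(y)|\,d\mu=o(\mu(\mathbb B(y,r)))$ as $r\to0$.*
2. *The set of $y$ such that $\mu'(\mathbb B(y,r))<\varepsilon\mu(\mathbb B(y,r))$ for some $r\le1$ has $\mu'$-measure at most $C\varepsilon$.*

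*Proof.* Both are standard consequences of Besicovitch's covering theorem [15, Chapter 2]. ∎

**Lemma A.2.** *Let $0<r'\le r/2$ and $K>0$. The set $S$ of points $y$ in the supports of $\mu$ and $\mu'$ such that*
$$\frac{\mu'(\mathbb B(y,r'))}{\mu(\mathbb B(y,r'))}<\frac1K\,\frac{\mu'(\mathbb B(y,r))}{\mu(\mathbb B(y,r))}$$
*satisfies $\mu'(S)\le C/K$.*

*Proof.* Partition the space into cubes $Q$ of diameter $r/2$. Let $Q'$ and $Q''$ be the closed neighbourhoods of $Q$ of radii $r'$ and $r$. For $y\in S\cap Q$ we have $Q'\subseteq\mathbb B(y,r)\subseteq Q''$, so
$$\mu'(\mathbb B(y,r'))\le K^{-1}\mu'(Q'')\,\mu(\mathbb B(y,r'))/\mu(Q').$$
The balls of radius $r'$ about a maximal $r'$-separated subset of $S\cap Q$ cover $S\cap Q$, lie in $Q'$, and have bounded overlap. Hence $\mu'(S\cap Q)\le CK^{-1}\mu'(Q'')$. Now sum over $Q$, using the bounded overlap of the sets $Q''$. ∎

**Lemma A.3** (cf. [11]). *Let $\mu$ be a measure on $\mathbb R^p\times\mathbb R^q$, with marginal $\bar\mu$ on $\mathbb R^p$ and conditional measures $\mu_x$. If $\dim\bar\mu\ge s$ and $\dim\mu_x\ge s'$ for almost every $x$, then $\dim\mu\ge s+s'$.*

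*Proof.* Fix $\varepsilon>0$. Let $G_n$ be the set of $(x,y)$ such that $\bar\mu(\mathbb B(x,r))\le r^{s-\varepsilon}$ and $\mu_x(\mathbb B(y,r))\le r^{s'-\varepsilon}$ for all $r\le1/n$. The union of the sets $G_n$ has full measure. For $z\in G_n$ and $r\le1/(2n)$, disintegration gives
$$\mu(G_n\cap\mathbb B(z,r))\le r^{s-\varepsilon}(2r)^{s'-\varepsilon}.$$
By Lemma A.1(1), almost every point of $G_n$ is a density point of $G_n$. The assertion follows. ∎

## Appendix B. A Lacunary Estimate

**Lemma B.1.** *Let $Av=\xi v$ with $|\xi|>1$, and let $j\in\mathbb Z^d$ satisfy $j\cdot v\ne0$. For every set $I$ of $N$ integers,*
$$\Big\|\sum_{n\in I}c_n\chi_{B^nj}\Big\|_{L^4(P)}\le C\sqrt N\max_n|c_n|,$$
*where $C$ depends only on $\xi$.*

*Proof.* The fourth power of the left side is at most $\max|c_n|^4$ times the number of solutions in $I^4$ of
$$B^{n_1}j+B^{n_2}j=B^{n_3}j+B^{n_4}j.$$
Pairing with $v$ gives $\xi^{n_1}+\xi^{n_2}=\xi^{n_3}+\xi^{n_4}$. The quotient $|\xi^{n_3}+\xi^{n_4}|/|\xi|^{\max(n_3,n_4)}$ lies between $1-1/|\xi|$ and $2$. So, given $(n_1,n_2)$, there are boundedly many possibilities for $\max(n_3,n_4)$, and each of them determines the other exponent. There are therefore at most $CN^2$ solutions. ∎

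## References

[1] K. Barański, B. Bárány and J. Romanowska, *On the dimension of the graph of the classical Weierstrass function*, Adv. Math. 265 (2014), 32–59.

[2] Y. Benoist and J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011), 1111–1162.

[3] L. J. Díaz, K. Gelfert, M. Gröger and T. Jäger, *Hyperbolic graphs: critical regularity and box dimension*, arXiv:1702.06416.

[4] K. Falconer, *Techniques in Fractal Geometry*, Wiley, 1997.

[5] D.-J. Feng and H. Hu, *Dimension theory of iterated function systems*, Comm. Pure Appl. Math. 62 (2009), 1435–1500.

[6] P. Frederickson, J. L. Kaplan, E. D. Yorke and J. A. Yorke, *The Liapunov dimension of strange attractors*, J. Differential Equations 49 (1983), 185–207.

[7] M. Hochman, *Geometric rigidity of ×m invariant measures*, J. Eur. Math. Soc. 14 (2012), 1539–1563.

[8] Iuzhakov, *Hausdorff dimension of Weierstrass cosine graphs for real bases*, preprint (2026), doi:10.5281/zenodo.24395193.

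[9] J. L. Kaplan, J. Mallet-Paret and J. A. Yorke, *The Lyapunov dimension of a nowhere differentiable attracting torus*, Ergodic Theory Dynam. Systems 4 (1984), 261–281.

[10] F. Ledrappier, *On the dimension of some graphs*, Contemp. Math. 135 (1992), 285–293.

[11] F. Ledrappier and L.-S. Young, *The metric entropy of diffeomorphisms, Part II*, Ann. of Math. 122 (1985), 540–574.

[12] J. Li, W. Pan, Y. Tong and D. Xu, *Dimensions of surface repellers and attractors of non-linear planar IFSs*, arXiv:2608.30744.

[13] P. Liu, *Hausdorff dimension of graphs of Weierstrass-type functions*, arXiv:2612.15169.

[14] P. T. Maker, *The ergodic theorem for a sequence of functions*, Duke Math. J. 6 (1940), 27–30.

[15] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[16] H. Ren and W. Shen, *A dichotomy for the Weierstrass-type functions*, Invent. Math. 226 (2021), 1057–1100.

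[17] H. Ren and W. Shen, *The high-dimensional Weierstrass functions*, arXiv:2404.06778.

[18] W. Shen, *Hausdorff dimension of the graphs of the classical Weierstrass functions*, Math. Z. 289 (2018), 223–266.

[19] M. Wu, *Projection theorems with countably many exceptions and applications to the exact overlaps conjecture*, arXiv:2503.21923.
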